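\documentclass[reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumitem}
\usepackage[hidelinks]{hyperref}

\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}\newcommand{\PP}{\mathbb P}\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Y}{\mathbb Y}
\newcommand{\HA}{\mathbf{HA}}\newcommand{\bH}{\mathbf H}\newcommand{\bP}{\mathbf P}
\newcommand{\sH}{\mathsf H}\newcommand{\sW}{\mathsf W}\newcommand{\sU}{\mathsf U}
\newcommand{\fM}{\mathfrak M}\newcommand{\fN}{\mathfrak N}\newcommand{\fP}{\mathfrak P}
\newcommand{\fU}{\mathfrak U}\newcommand{\fB}{\mathfrak B}\newcommand{\fX}{\mathfrak X}
\newcommand{\fY}{\mathfrak Y}\newcommand{\fL}{\mathfrak L}\newcommand{\fG}{\mathfrak G}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}\newcommand{\fr}{\mathfrak r}\newcommand{\fk}{\mathfrak k}
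\newcommand{\alg}{\mathsf{alg}}\newcommand{\sst}{\mathsf{ss}}
\newcommand{\Hom}{\mathsf{Hom}}\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\Sym}{\mathsf{Sym}}\newcommand{\supp}{\mathsf{supp}}
\newcommand{\cotimes}{\mathbin{\widehat\otimes}}

\numberwithin{section}{part}
\renewcommand{\thepart}{\Roman{part}}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem*{corintro}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Cohomological Hall algebras of configurations of $(-2)$-curves]
{Cohomological Hall algebras of configurations of $(-2)$-curves and loop Kac--Moody algebras}
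\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Z$ be a connected union of $(-2)$-curves on a smooth quasi-projective surface $X$, any two of which have intersection number at most one. We give generators and relations for the subalgebra of algebraic cycles in the nilpotent cohomological Hall algebra $\HA_{X,Z}$. It is the completed enveloping algebra of a half of a double loop Kac--Moody algebra attached to the dual graph of $Z$. Diaconescu, Porta, Sala, Schiffmann and Vasserot proved this for Dynkin graphs.

This subalgebra is the whole of $\HA_{X,Z}$ for the Kodaira fibers $IV$, $I_n^\ast$, $IV^\ast$, $III^\ast$, $II^\ast$ of an elliptic surface with a section, where one obtains a triple loop algebra. The same holds for a family of surfaces realizing every star-shaped graph, including the wild ones. Equivariantly, the algebra is glued from the Yangians attached to the singularities $A_1$ and $A_2$. The method also identifies the negative half of the multi-parameter Yangian of any simply laced quiver with its nilpotent cohomological Hall algebra.
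\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

Let $X$ be a smooth quasi-projective complex surface, let $Z\subset X$ be a proper curve, and let $T$ be a torus acting on the pair. The equivariant Borel--Moore homology of the stack of coherent sheaves set-theoretically supported on $Z$ is a topological algebra, the \emph{nilpotent cohomological Hall algebra} (COHA) $\HA^T_{X,Z}$ of \cite{DPSSV1}. It is the algebra of Hecke operators that modify sheaves along $Z$. We omit $T$ from the notation when it is trivial.

\subsection*{Modifications along the exceptional curve of a Kleinian singularity}

The algebra of modifications at points was described in \cite{KV,MMSV}. The first description for a curve is due to Diaconescu, Porta, Sala, Schiffmann and Vasserot \cite[Theorem~A]{DPSSV}. They take $Z$ to be the exceptional curve of a Kleinian resolution, with simple Lie algebra $\fg$. They prove that $\HA_{X,Z}$ is the completed enveloping algebra of a half of the universal central extension of $\fg[s^{\pm1},t]$, and that $\HA^T_{X,Z}$ is a completed half $\Y^+_\infty$ of the affine Yangian. Sala, Schiffmann and Shimpi \cite{SSS} extended this to Kleinian orbifolds. Both arguments pass to an affine quiver through the McKay correspondence, and so require a Dynkin graph.

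\subsection*{Modifications along other curves}

Generators for the COHA of Higgs sheaves on a smooth curve were found in \cite{SS}, and DeHority \cite{DeH} constructed actions of toroidal algebras from elliptic surfaces. Davison, Hennecart, Kinjo, Schiffmann and Vasserot \cite{DHKSV} showed that the COHA of a symplectic surface contains the enveloping algebra of its primitive elements as a dense subalgebra. To our knowledge, no presentation of $\HA_{X,Z}$ was known outside the Kleinian case.

A candidate is proposed in the introduction of \cite{DPSSV}. Given a simple graph, take one copy of $\Y^+_\infty$ of type $A_1$ for each vertex. Impose the relations of type $A_2$ along the edges, and let the other pairs commute. For an affine graph, this should be a half of a \emph{triple loop Yangian}. We show that this construction, suitably completed, is realized geometrically.

\subsection*{Main results}

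A \emph{configuration} is a reduced curve $Z=\bigcup_{i\in I}C_i\subset X$ with
\[
C_i\simeq\PP^1,\qquad C_i^2=-2,\qquad C_i\cdot C_j\le 1\quad (i\ne j).
\]
Let $Q$ be its dual graph, with Cartan matrix $a_{ij}=-C_i\cdot C_j$. We make no definiteness assumption on this matrix, and $X$ need not be symplectic. Let $\HA^{T,\alg}_{X,Z}\subset\HA^T_{X,Z}$ be the closure of the span of the classes of algebraic cycles. It contains the fundamental classes of all irreducible components of the moduli stack, and it is stable under tautological classes. We will see that it is the subalgebra of classes of lowest weight.

Put $R=\Q[s^{\pm1},t]$, $R_-=s^{-1}\Q[s^{-1},t]$ and $K=\Omega^1_R/dR$. Let $K_-\subset K$ be the part of negative degree in $s$. Let $\fL_Q$ be the Lie algebra generated by symbols $e_i(f)$ for $f\in R$, $h_i(f)$ for $f\in R_-$, and $c(\kappa)$ for $\kappa\in K_-$, each linear in its argument, with the relations
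\begin{align}
&c(\kappa)\text{ is central},\qquad [h_i(f),h_j(g)]=a_{ij}\,c(g\,df),\tag{L1}\label{L1}\\
&[h_i(f),e_j(g)]=a_{ij}\,e_j(fg),\tag{L2}\label{L2}\\
&[e_i(f),e_j(g)]=0\quad\text{if }a_{ij}\ge0,\tag{L3}\label{L3}\\
&[e_i(f),e_j(g)]=[e_i(fg),e_j(1)],\qquad [e_i(f),[e_i(f'),e_j(g)]]=0\quad\text{if }a_{ij}=-1.\tag{L4}\label{L4}
\end{align}
As in \cite{DPSSV}, the Hall product is twisted by a sign, see \S\ref{ss:hall}.

\begin{thmintro}[Theorem~\ref{thm:main}, Proposition~\ref{prop:uce}]\label{A}
Let $Z$ be any connected configuration.
\begin{enumerate}[label=(\roman*)]
\item There is an isomorphism of topological algebras
\[
\HA^{\alg}_{X,Z}\simeq\widehat\sU(\fL_Q),
\]
where $\widehat\sU$ is the completion of the enveloping algebra defined in \S\ref{ss:proofA}.
\item If $Q$ is the affine graph of $\fg$, then $\fL_Q$ is a half of the universal central extension of the triple loop algebra $\fg[z^{\pm1},s^{\pm1},t]$.
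\end{enumerate}
\end{thmintro}

In particular, $\HA^\alg_{X,Z}$ depends only on the graph. The equivariant form of the result is the following.

\begin{thmintro}[Theorem~\ref{thm:glue}]\label{B}
Let $Z$ be a connected configuration. Assume that $T$ is trivial if $Z$ is not simply connected. Then $\HA^{T,\alg}_{X,Z}$ is the completed amalgam of the algebras $\HA^T_{X,C_i\cup C_j}$ along the algebras $\HA^T_{X,C_i}$.
\end{thmintro}

The next theorem gives cases where these results describe the entire COHA.

\begin{thmintro}[Theorem~\ref{thm:pure}]\label{C}
We have $\HA^{T,\alg}_{X,Z}=\HA^T_{X,Z}$ if $Q$ is Dynkin, and in each of the following cases.
\begin{enumerate}[label=(\alph*)]
\item\label{Ca} $X$ is a relatively minimal projective elliptic surface with a section, and $Z$ is the support of a fiber of type $IV$, $I_n^\ast$, $IV^\ast$, $III^\ast$ or $II^\ast$.
\item\label{Cb} $X$ is the minimal resolution of the coarse space of the cotangent bundle of an orbifold projective line, with arbitrary orders $p_1,\dots,p_k$, and $Z$ is the preimage of the zero section.
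\end{enumerate}
\end{thmintro}

Case \ref{Ca} covers $\widetilde A_2$ and all affine graphs of types $D$ and $E$. In case \ref{Cb}, $Q$ is the star whose arms have lengths $p_1-1,\dots,p_k-1$, and $\Gm$ acts by scaling the cotangent fibers.

\begin{corintro}
In case \ref{Cb} with $T=\Gm$, the amalgam of Theorem~\ref{B} equals $\HA^T_{X,Z}$. It is a topologically free deformation of $\widehat\sU(\fL_Q)$ over $\Q[\hbar]$.
\end{corintro}

For the orders $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ and $(2,3,6)$, this is a geometric construction and a PBW theorem for the proposed triple loop Yangians of types $D_4$, $E_6$, $E_7$ and $E_8$.

Our method also applies to quivers. In \cite[\S II.6]{DPSSV} one finds a surjection $\Phi$ from the negative half of the multi-parameter Yangian of a quiver onto its nilpotent COHA. It is conjectured there to be bijective over the field of fractions of the equivariant parameters, and the affine case is proved with two parameters. See \cite{NSS} for the localized $K$-theoretic analogue and \cite{JN} for related shuffle descriptions.

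\begin{thmintro}[Theorem~\ref{thm:quiver}]\label{D}
If the underlying graph of the quiver has no loops and no multiple edges, then $\Phi$ is an isomorphism, without any localization.
\end{thmintro}

\subsubsection*{Strategy of proof}

An ordering $w$ of the components filters every sheaf by its supports. This does not directly give a basis of the COHA, because the Euler characteristics of the steps are unbounded in both directions. It does give a basis of the homology of a closed substack $\fB_w$ on which they are bounded below. The finitely many $\fB_w$ cover the moduli stack, so in lowest weight all relations come from the intersections $\fB_w\cap\fB_{w'}$. A sorting argument reduces to orderings that differ by one adjacent transposition, and then only two components are involved. This proves Theorem~\ref{B}. Theorem~\ref{A} follows by applying the main theorem of \cite{DPSSV} in types $A_1$ and $A_2$ only.

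Coverings of nilpotent varieties by closed subsets go back to Lusztig \cite{Lus}, and they give generators of quiver COHAs in \cite{SV}. Here we use their intersections to obtain relations. The authors of \cite{DPSSV} also announce a PBW theorem for reducible curves in a companion paper, which we have not seen. The preparatory results of \S\ref{s:filtration} are of that kind.

\subsection*{Further directions}

If $Z$ is not simply connected, then $\HA^\alg_{X,Z}\neq\HA_{X,Z}$, because the stack $Z\times B\Gm$ of sheaves of length one has odd homology. We expect equality for every simply connected configuration, but we have proved it only in the cases of Theorem~\ref{C}. Components with $C_i\cdot C_j\ge2$ are not treated. Finally, Theorem~\ref{B} reduces the search for closed formulas for the equivariant relations to types $A_1$ and $A_2$, but does not supply such formulas.

\subsection*{Structure of the paper}

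Part~\ref{p:glue} is geometric. \S\ref{s:recall} recalls weights and Hall products, \S\ref{s:filtration} studies the filtration by supports, and \S\ref{s:glue} proves Theorem~\ref{B}. In Part~\ref{p:lie}, \S\ref{s:lie}, \S\ref{s:pure} and \S\ref{s:quiver} prove Theorems~\ref{A}, \ref{C} and \ref{D}. Appendix~\ref{s:app} treats zero-dimensional sheaves on a configuration with cycles.

\part{Gluing nilpotent cohomological Hall algebras}\label{p:glue}

\subsubsection*{Notation}

We write $\sH(-)$ for $T$-equivariant Borel--Moore homology with rational coefficients. Tensor products are over $\Q$. Stacks carry their reduced structure, and the quasi-compact ones below are quotient stacks. A sheaf of dimension at most one is called \emph{torsion-free} if it has no nonzero zero-dimensional subsheaf. The word \emph{pure} always refers to weights. For $J\subset I$, put $Z_J=\bigcup_{i\in J}C_i$.

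\section{Recollection on weights and Hall multiplication}\label{s:recall}

In this section, we collect the properties of lowest weight homology that we need, and we establish purity in the simplest cases.

\subsection{Lowest weight homology}

For a quasi-compact stack $\fX$, the group $\sH_d(\fX)$ has weights $\ge-d$. Set $\sW(\fX)=\bigoplus_dW_{-d}\sH_d(\fX)$. We call $\fX$ \emph{pure} if $\sW(\fX)=\sH(\fX)$ for the trivial torus. A stack with a finite stratification by pure stacks is pure.

\begin{lemma}\label{lem:W}
\hfill
\begin{enumerate}
\item\label{W1} For $\fY\subset\fX$ closed, the sequence $\sW(\fY)\to\sW(\fX)\to\sW(\fX\smallsetminus\fY)\to0$ is exact.
\item\label{W2} For a finite closed covering $\fX=\bigcup\fX_a$, the following sequence is exact:
\[
\textstyle\bigoplus_{a<b}\sW(\fX_a\cap\fX_b)\to\bigoplus_a\sW(\fX_a)\to\sW(\fX)\to0.
\]
\item\label{W3} The map $\sW(\fX)\otimes\sW(\fY)\to\sW(\fX\times\fY)$ is onto.
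\item\label{W4} If $\fX$ is pure, then $\sW(\fX)=\sH(\fX)$, and this surjects onto the non-equivariant homology of $\fX$. For any graded lift $V\subset\sH(\fX)$ of the latter and any $\fY$, we have $V\otimes\sH(\fY)\simeq\sH(\fX\times\fY)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $W_{-d}$ is exact and kills $\sH_{d-1}$. Applying it to the localization and Mayer--Vietoris sequences gives \eqref{W1}, and \eqref{W2} for two subsets. The general case of \eqref{W2} follows by induction. For trivial $T$, \eqref{W3} is the K\"unneth formula. Now apply \eqref{W1} to $\fX\times\{0\}\subset\fX\times\mathbb A^1$, successively for a basis of characters of $T$. This shows that $\sW(\fX)\otimes_{\sH^\bullet_T}\Q$ is the non-equivariant $\sW(\fX)$, so \eqref{W3} follows from the graded Nakayama lemma. In \eqref{W4}, the Leray spectral sequence over $BT$ degenerates for weight reasons, and the Leray--Hirsch argument applies.
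\end{proof}

If $\fX$ is not quasi-compact, then $\sH(\fX)$ and $\sW(\fX)$ denote the limits over quasi-compact open substacks, taken in each degree. These spaces are linearly compact in each degree, and all topological notions are understood degree by degree. Limits of finite-dimensional spaces are exact. Hence Lemma~\ref{lem:W} remains true with completed tensor products and continuous lifts, where \emph{pure} now means exhausted by pure quasi-compact open substacks. A continuous linear map between linearly compact spaces has closed image, and it has a continuous section if it is onto.

\subsection{Hall multiplication with supports}\label{ss:hall}

The \emph{class} of a sheaf $F$ supported on $Z$ is $\gamma=(\beta,n)$, where $\beta=\sum m_iC_i$ is its fundamental one-cycle and $n=\chi(F)$. We write $\chi(\gamma)=n$ and $\supp\,\beta=\{i\mid m_i>0\}$. Let $\fM_\gamma$ be the stack of such sheaves, and let $\fP_\gamma$ be the open substack of torsion-free ones. Fix an ample line bundle $L$. Let $\fU_\ell\subset\fM_\gamma$ be the locus where every nonzero quotient of $F\otimes L^\ell$ has positive Euler characteristic. By \cite{DPSSV1}, $\fM_\gamma$ is a closed substack of the stack of properly supported sheaves on $X$, and the $\fU_\ell$ exhaust it by quasi-compact open substacks.

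The Hall product on $\HA^T_{X,Z}=\bigoplus_\gamma\sH(\fM_\gamma)$ is a Gysin pullback to the stack of short exact sequences, followed by a proper pushforward. The right-hand factor corresponds to the subsheaf. Following \cite[\S III.7.2]{DPSSV}, we multiply it by $(-1)^{\langle\beta,\beta'\rangle}$, where $\langle-,-\rangle$ is the Euler form of a fixed orientation of $Q$. An element of $\sH_d(\fM_\gamma)$ has class $\gamma$ and \emph{vertical degree} $\beta^2-d$. Both are additive.

The pullback and the pushforward are compatible with base change to closed substacks, and they respect weights up to a Tate twist. Suppose that $\fX',\fX'',\fX$ are closed substacks, and that $\fX$ contains every sheaf having a subsheaf in $\fX''$ with quotient in $\fX'$. We then get a \emph{product with supports}
\[
\sH(\fX')\cotimes\sH(\fX'')\longrightarrow\sH(\fX).
\]
It is continuous and associative, it commutes with enlarging the supports, and it preserves $\sW$. In particular
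\[
\bH=\textstyle\bigoplus_\gamma\bH_\gamma,\qquad\bH_\gamma=\sW(\fM_\gamma),
\]
is a closed subalgebra. We write $\bH_J$ for the same algebra built from $Z_J$, and we abbreviate $\bH_i=\bH_{\{i\}}$ and $\bH_{ij}=\bH_{\{i,j\}}$. Pushforward gives algebra morphisms $\bH_J\to\bH$. A superscript $0$ denotes the part with $\beta=0$.

\subsection{First purity results}

For a locally closed subset $Y\subset X$, let $\fN(Y)$ be the stack of zero-dimensional sheaves on $X$ supported on $Y$.

\begin{lemma}\label{lem:zero}
Let $p\in C_i$ be a $T$-fixed point.
\begin{enumerate}
\item The stacks $\fN(p)$ and $\fN(C_i\smallsetminus p)$ are pure, and their homology is spanned by algebraic cycles.
\item Let $E_{i,p}\subset\bH_i^0$ lift the non-equivariant homology of $\fN(C_i\smallsetminus p)$. Let $Y\subset Z$ be closed and $T$-stable, with $Y\cap C_i=\{p\}$ and $\fN(Y)$ pure. Then $\fN(Y\cup C_i)$ is pure, and multiplication gives
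\[
E_{i,p}\otimes\sH(\fN(Y))\simeq\sH(\fN(Y\cup C_i)).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The formal neighborhood of $C_i$ is that of the zero section of $T^\ast\PP^1$. So $\fN(C_i\smallsetminus p)$ is the stack of commuting matrices $(x,y)$ with $y$ nilpotent, and $\fN(p)$ is the locus where $x$ is nilpotent too. Stratify by the orbit of $y$. For $\fN(p)$, stratify further by the orbit of $x$ in the reductive quotient of the centralizer of $y$. Each stratum is the quotient of an affine space by a connected group. This proves (1).

For (2), stratify by the length of the part supported on $Y$. The strata are the components of $\fN(C_i\smallsetminus p)\times\fN(Y)$, so they are pure. On the associated graded, multiplication is the isomorphism of Lemma~\ref{lem:W}\eqref{W4}.
\end{proof}

Suppose that $Z$ is connected and simply connected. Number its components so that each $C_1\cup\dots\cup C_k$ is connected. For $k>1$, the curve $C_k$ then meets the union of the earlier ones in a single point $p_k$. By Lemma~\ref{lem:zero}, $\fN(Z)$ is pure.

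Fix $\gamma=(\beta,n)$. Call $(\beta',n')$ \emph{smaller} than $\gamma$ if $0<n'\le n$, the divisor $\beta'\neq0$ is effective, and $\beta-\beta'$ is numerically equivalent to an effective divisor or to zero. Here we work on a smooth compactification of $X$. There are finitely many such numerical classes. So we may choose a \emph{generic} polarization, for which two of them have the same slope only if they are numerically proportional. We write $\fM^\sst_{\gamma'}\subset\fM_{\gamma'}$ for the semistable locus.

\begin{lemma}\label{lem:HN}
\hfill
\begin{enumerate}
\item\label{HN1} Suppose that, for some polarization, $\fM^\sst_{\gamma'}$ is pure for all $\gamma'$ smaller than $\gamma$. Then $\fU_0\cap\fP_\gamma$ is pure. If $\fN(Z)$ is pure, then so is $\fU_0\subset\fM_\gamma$.
\item\label{HN2} If the polarization is generic and $\gamma'=(\beta',n')$ is smaller than $\gamma$ with $\beta'^2<0$, then $\fM^\sst_{\gamma'}$ is empty or of the form $B\mathsf{GL}_m$.
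\item\label{HN3} If $Q$ is a disjoint union of Dynkin graphs, then all $\fM_\gamma$ and $\fP_\gamma$ are pure, and algebraic cycles span a dense subspace of their homology.
\end{enumerate}
\end{lemma}

\begin{proof}
For any polarization, $\fU_0$ is the finite union of the Harder--Narasimhan strata whose factors all have $\chi>0$. The bundle $\omega_X$ has degree zero on each $C_i$. So Serre duality gives $\Ext^2(G,G')=0$ for semistable $G,G'$ with $G'$ of larger slope. Each stratum is therefore an iterated vector bundle stack over a product of semistable stacks and a component of $\fN(Z)$. This proves \eqref{HN1}.

In \eqref{HN2}, let $E,E'$ be stable factors of sheaves in $\fM^\sst_{\gamma'}$. Their classes are proportional to $\gamma'$. Thus $\chi(E,E)$ is positive and even, while $\Hom(E,E)$ and $\Hom(E,E\otimes\omega_X)$ have dimension at most one. It follows that $E\otimes\omega_X\simeq E$ and $\Ext^1(E,E)=0$. Then $\chi(E,E')>0$ forces $E'\simeq E$, and the only semistable sheaf is some $E^{\oplus m}$.

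Tensoring by $L^\ell$ identifies $\fU_\ell$ with $\fU_0$ for another class. Hence \eqref{HN3} follows from these stratifications and Lemma~\ref{lem:zero}.
\end{proof}

In particular, $\bH_J=\HA^T_{X,Z_J}$ whenever $|J|\le2$.

\section{The filtration by supports}\label{s:filtration}

In this section, we compute the homology of certain closed substacks of $\fM_\gamma$ in terms of subcurves of $Z$.

\subsection{Strata}

For $J\subset I$, let $F_J$ be the largest subsheaf of $F$ whose fundamental one-cycle is supported on $Z_J$. It contains the maximal zero-dimensional subsheaf $F_\emptyset$. Put $\chi_J(F)=\chi(F_J)$ and $\beta_J=\sum_{i\in J}m_iC_i$. Then $\chi_J(F)$ is the largest Euler characteristic of a subsheaf with fundamental cycle $\beta_J$. Since relative Quot schemes are proper, $\chi_J$ is upper semicontinuous, and it is bounded above on quasi-compact substacks.

A \emph{chain} is a sequence $\mathbf J=(\emptyset=J_0\subset J_1\subset\dots\subset J_m)$ with $\supp\,\beta\subset J_m$. The \emph{factors} of $F$ are $G_0=F_\emptyset$ and $G_k=F_{J_k}/F_{J_{k-1}}$. The \emph{type} of $F$ is the sequence $(\gamma_0,\dots,\gamma_m)$ of their classes. For $k>0$, the sheaf $G_k$ is torsion-free and supported on $Z_{J_k\smallsetminus J_{k-1}}$. Therefore
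\[
\Ext^2(G_k,G_l)=\Hom(G_l,G_k\otimes\omega_X)^\vee=0\qquad(l<k).
\]
So the stack of filtered sheaves with such factors is an iterated vector bundle stack over
\begin{equation}\label{eq:base}
\fP_{\gamma_m}\times\dots\times\fP_{\gamma_1}\times\fM_{\gamma_0}.
\end{equation}
Its map to the stratum of sheaves of this type is representable, proper and bijective. Hence the stratum has the same homology as \eqref{eq:base}, up to a shift and a Tate twist.

Order the strata by the upper semicontinuous function $\nu=\sum_k\chi_{J_k}$. A filtration with factors of classes $\gamma_0,\dots,\gamma_m$ is contained in the filtration $F_{J_\bullet}$. Thus it equals $F_{J_\bullet}$ on the stratum of that type, and otherwise it exists only on strata with larger $\nu$. By base change we obtain the following triangularity property.
\begin{enumerate}[label=(T)]
\item\label{T} For $u_k\in\sH(\fM_{\gamma_k})$, the product $u_m\cdots u_0$ is supported on the stratum of type $(\gamma_k)$ and on strata with larger $\nu$. Up to sign, its restriction to the former is the restriction of $u_m\boxtimes\dots\boxtimes u_0$ to \eqref{eq:base}.
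\end{enumerate}
The same holds for products with supports.

\begin{lemma}\label{lem:span}
Let $\fX\subset\fM_\gamma$ be closed. For each type occurring in $\fX$, suppose given closed substacks $\fX_k\subset\fM_{\gamma_k}$ with two properties: every $F\in\fX$ of this type has its factors in the $\fX_k$, and every sheaf with a filtration whose successive quotients lie in $\fX_0,\dots,\fX_m$ belongs to $\fX$. Then the products $u_m\cdots u_0$ with $u_k\in\sW(\fX_k)$ span a dense subspace of $\sW(\fX)$.
\end{lemma}

\begin{proof}
A quasi-compact open substack $\fU\subset\fX$ meets finitely many strata. By \ref{T} and Lemma~\ref{lem:W}\eqref{W1},\eqref{W3}, the products of a given type span $\sW$ of the corresponding stratum of $\fU$. By descending induction on $\nu$ and Lemma~\ref{lem:W}\eqref{W1}, the products of all types span $\sW(\fU)$.
\end{proof}

\begin{corollary}\label{cor:gen}
For any ordering $(i_1,\dots,i_r)$ of $I$, the image of $\bH_{i_r}\otimes\dots\otimes\bH_{i_1}$ is dense in $\bH$. Moreover $\bH=\HA^{T,\alg}_{X,Z}$, and its vertical degrees are nonnegative.
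\end{corollary}

\begin{proof}
Filter $F$ instead by its largest subsheaves set-theoretically supported on $C_{i_1}\cup\dots\cup C_{i_k}$. The $k$-th factor is any sheaf on $C_{i_k}$ with no nonzero subsheaf supported on the earlier components. This is an open condition. The semicontinuity, the vanishing of $\Ext^2$ and \ref{T} hold as before. So the proof of Lemma~\ref{lem:span} gives the first claim.

By Lemma~\ref{lem:HN}\eqref{HN3} for the curves $C_i$, the space $\sW$ of each stratum of a quasi-compact open $\fU$ is spanned by algebraic cycles. Their closures span $\sW(\fU)$. Conversely, cycle classes have lowest weight. The last claim reduces to $\bH_i$, where the strata of Lemmas~\ref{lem:zero} and \ref{lem:HN} have dimension at most $\beta^2/2$.
\end{proof}

\subsection{A PBW decomposition with supports}

Suppose that $J=\supp\,\beta$ has one or two elements. By Lemmas~\ref{lem:HN}\eqref{HN3} and \ref{lem:W}, the non-equivariant homology of $\fP_\gamma$ has a continuous graded lift to $\bH_J$. We fix one and call its image $\bP_\gamma$. We also set $\bP_0=\Q\cdot1$. For a chain $\mathbf J$ and $c\in\Z$, consider the closed substack
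\[
\fB^c_{\mathbf J}=\{F\in\fM_\gamma\mid\chi_{J_k}(F)\ge-c\text{ for }0<k<m\}.
\]

\begin{proposition}\label{prop:PBW}
Assume that $|J_k\smallsetminus J_{k-1}|\le2$ for all $k$. Then the product with supports is a topological isomorphism
\[
\prod\ \bP_{\gamma_m}\cotimes\cdots\cotimes\bP_{\gamma_1}\cotimes\bH_{\gamma_0}\xrightarrow{\ \sim\ }\sW(\fB^c_{\mathbf J}),
\]
where the direct product runs over the types occurring in $\fB^c_{\mathbf J}$.
\end{proposition}

\begin{proof}
All $\chi_{J_k}$ are bounded below on $\fB^c_{\mathbf J}$. So each open substack $\{\nu\le a\}$ of it is a finite union of strata. By Lemma~\ref{lem:W}\eqref{W4}, the homology of a stratum is $\bP_{\gamma_m}\cotimes\cdots\cotimes\bP_{\gamma_1}\cotimes\sH(\fM_{\gamma_0})$. By \ref{T}, each of its classes extends across the strata with larger $\nu$. Hence all connecting maps vanish. Letting $a\to\infty$ proves the statement with $\sH$ in place of $\sW$ on both sides. In particular, the map in the statement is injective. Its image is closed, and it is dense by the proof of Lemma~\ref{lem:span}.
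\end{proof}

For $m=1$ we have $\fB^c_{\mathbf J}=\fM_\gamma$. Thus
\begin{equation}\label{eq:torsion}
\bH_{(\beta,n)}\simeq\textstyle\prod_{d\ge0}\bP_{(\beta,n-d)}\cotimes\bH_{(0,d)}\qquad\text{if }1\le|\supp\,\beta|\le2.
\end{equation}

\subsection{Sorting the components}

An ordering $w=(i_1,\dots,i_r)$ of $I$ defines the chain $J_k=\{i_1,\dots,i_k\}$, and hence closed substacks $\fB^c_w$. Two orderings are \emph{adjacent} if they differ by exchanging two consecutive entries. Put $N=\sum_{i\ne j}m_im_j\,C_i\cdot C_j$.

\begin{proposition}\label{prop:sort}
Let $c\ge\max(0,N-n)$.
\begin{enumerate}
\item The substacks $\fB^c_w$ cover $\fM_\gamma$.
\item If $F\in\fB^c_w\cap\fB^c_{w'}$, then $w$ and $w'$ are joined by a sequence of adjacent orderings $v$, all of which satisfy $F\in\fB^{c+N}_v$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $d=\chi_\emptyset(F)$ and $a_i=\chi_{\{i\}}(F)-d$. We first show that
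\begin{equation}\label{eq:additive}
0\le\chi_J(F)-d-\textstyle\sum_{i\in J}a_i\le N.
\end{equation}
Replacing $F$ by $F_J/F_\emptyset$, we may assume that $J=I$ and that $F$ is torsion-free. Put $G_i=F/F_{I\smallsetminus\{i\}}$. The inclusions $\bigoplus F_{\{i\}}\subset F\subset\bigoplus G_i$ have zero-dimensional cokernels, so $\sum a_i\le\chi(F)\le\sum\chi(G_i)$. The equation of $D_i=\sum_{j\ne i}m_jC_j$ kills $F$ at the generic point of each $C_j$ with $j\ne i$. So it induces a map $G_i(-D_i)\to F_{\{i\}}$. This map is generically bijective, hence injective. Therefore $\chi(G_i)\le a_i+m_iC_i\cdot D_i$, which proves \eqref{eq:additive}.

For an ordering $w$, put $S_k(w)=d+a_{i_1}+\dots+a_{i_k}$. Fix an ordering $w_F$ in which the $a_i$ decrease. The sequence $S_k(w_F)$ is concave. It starts at $d\ge0$ and ends at a value $\ge n-N$. So all its terms are $\ge-c$, and $F\in\fB^c_{w_F}$ by \eqref{eq:additive}. This proves (1).

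If $F\in\fB^c_w$, then $S_k(w)\ge-c-N$ for $0<k<r$. Pass from $w$ to $w_F$ by exchanging consecutive entries that are in the wrong order. No $S_k$ decreases in this process. So every intermediate ordering $v$ has $F\in\fB^{c+N}_v$. Doing the same for $w'$ proves (2).
\end{proof}

\section{The gluing theorem}\label{s:glue}

In this section, we define completed amalgams by a universal property and prove Theorem~\ref{B}.

\subsection{Admissible algebras}

\begin{definition}\label{def:adm}
An \emph{admissible algebra} is a unital $\sH^\bullet_T$-algebra $B$, graded by class $\gamma\in\N^I\times\Z$ and by vertical degree in $\N$, with a complete separated linear topology on each graded piece. For every open subspace $V$ of a graded piece $B_\lambda$, we require the following.
\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} If $\lambda=\lambda'+\lambda''$, there are open subspaces $V'\subset B_{\lambda'}$ and $V''\subset B_{\lambda''}$ with $V'B_{\lambda''}+B_{\lambda'}V''\subset V$.
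\item\label{A2} We have $B_{\lambda'}B_{\lambda-\lambda'}\subset V$ whenever $\chi(\lambda')$ is sufficiently negative.
\end{enumerate}
\emph{Morphisms} are continuous graded algebra homomorphisms.
\end{definition}

The algebras $\bH$ and $\bH_J$ are admissible. Indeed, for sheaves in $\fU_\ell\subset\fM_\gamma$, the subsheaves and quotients of a given class form bounded families, and the Euler characteristics of the quotients are bounded below. Products of two admissible algebras and closed subalgebras are again admissible.

\begin{theorem}\label{thm:glue}
Let $Z$ be a connected configuration, with $T$ trivial if $Z$ is not simply connected. Let $B$ be admissible. Let $f_i\colon\bH_i\to B$ and $f_{ij}\colon\bH_{ij}\to B$ be morphisms compatible with the maps $\bH_i\to\bH_{ij}$. Then they are induced by a unique morphism $\bH\to B$.
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:glue}}

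Uniqueness follows from Corollary~\ref{cor:gen}. For existence, replace $B$ by the closed subalgebra of $\bH\times B$ generated by the images of all $\bH_i$ and $\bH_{ij}$. The first projection is then a morphism $\pi\colon B\to\bH$ such that $\pi f_J$ is the canonical map. It suffices to prove that $\pi$ is a topological isomorphism.

Put $B_J=f_J(\bH_J)$. Corollary~\ref{cor:gen} for $C_i\cup C_j$ gives $B_iB_j\subset B_{ij}\subset\overline{B_jB_i}$. We may thus reorder any word in the $B_i$, and we obtain:
\begin{equation}\label{eq:dense}
B_{i_r}\cdots B_{i_1}\text{ is dense in }B\text{ for every ordering of }I.
\end{equation}
To treat a class $\gamma$, it is enough to find a continuous linear map $\phi\colon\bH_\gamma\to B_\gamma$ with dense image such that $\pi\phi=\mathsf{id}$. Indeed, $\phi\pi$ is then the identity on a dense subspace, hence everywhere. We write $\sigma=\pi^{-1}$ in the classes already treated.

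\subsubsection*{Step 1: zero-dimensional sheaves}

The graded pieces of $\bH^0_J$ are finite-dimensional, so no closures are needed when $\beta=0$. If $Z$ is not simply connected, then $\pi\colon B^0\to\bH^0$ is bijective by Proposition~\ref{prop:cycles}. Otherwise, use the numbering and the points $p_k$ introduced after Lemma~\ref{lem:zero}, and put $E_k=E_{k,p_k}$. Each $B^0_k\cdots B^0_1$ is a subalgebra, and $\bH^0_k=E_k\cdot\sH(\fN(p_k))$ for $k>1$. Choose $j<k$ with $p_k\in C_j$. The maps $f_j$ and $f_k$ agree on $\sH(\fN(p_k))$, since both factor through $f_{jk}$. By induction on $k$, the product map
\[
E_r\otimes\dots\otimes E_2\otimes\bH^0_1\longrightarrow B^0
\]
is onto. Its composite with $\pi$ is bijective by Lemma~\ref{lem:zero}. Hence $\pi\colon B^0\to\bH^0$ is bijective.

\subsubsection*{Step 2: one or two components}

Suppose that $J=\supp\,\beta$ has one or two elements. Using \eqref{eq:torsion}, set $\phi(xy)=f_J(x)\sigma(y)$ for $x\in\bP_{(\beta,n-d)}$ and $y\in\bH_{(0,d)}$. By \ref{A1} and \ref{A2}, this extends to a continuous section of $\pi$. By \eqref{eq:torsion} for the curve $Z_J$, the image of $\phi$ contains the part of class $\gamma$ of $B_JB^0$. This part is dense in $B_\gamma$: apply \eqref{eq:dense} with the elements of $J$ on the left.

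Thus $\sigma$ is now defined in all classes with $|\supp\,\beta|\le2$. It is multiplicative on every product that lies in such a class.

\subsubsection*{Step 3: a map for each ordering}

Now let $\gamma$ be arbitrary, and let $w=(i_1,\dots,i_r)$. Using Proposition~\ref{prop:PBW}, define $\phi^c_w\colon\sW(\fB^c_w)\to B_\gamma$ by
\begin{equation}\label{eq:phi}
\phi^c_w(u_r\cdots u_1u_0)=\sigma(u_r)\cdots\sigma(u_1)\sigma(u_0)
\end{equation}
for $u_0\in\bH_{\gamma_0}$ and $u_k\in\bP_{\gamma_k}$. As $\nu\to\infty$, the largest of the numbers $\chi(\gamma_0+\dots+\gamma_k)$ tends to $+\infty$. The Euler characteristic of the complementary left factor then tends to $-\infty$. So $\phi^c_w$ is well defined and continuous by \ref{A1} and \ref{A2}. It is compatible with increasing $c$, and $\pi\phi^c_w$ is the pushforward to $\fM_\gamma$.

We claim that \eqref{eq:phi} holds more generally for all $u_0\in\bH_{(0,n_0)}$ and $u_k\in\bH_{(m_{i_k}C_{i_k},\,n_k)}$ such that $n_0+\dots+n_k\ge-c$ for $0<k<r$. Both sides are linear and continuous in each variable. By \eqref{eq:torsion}, we may therefore assume that $u_r=xy$ with $x$ in some $\bP_{\gamma'}$ and $y\in\bH^0$. (If $m_{i_r}=0$, take $x=1$.) Replace $(u_r,u_{r-1})$ by $(x,yu_{r-1})$. This lowers no partial sum. It preserves the left-hand side by associativity, and the right-hand side by Step~2. Repeating the process for $u_{r-1},\dots,u_1$ reduces the claim to the definition.

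\subsubsection*{Step 4: adjacent orderings}

Say that $\phi^c_w$ and $\phi^c_{w'}$ \emph{agree on} a closed substack $\fX\subset\fB^c_w\cap\fB^c_{w'}$ if they induce the same map on $\sW(\fX)$. Agreement passes to closed substacks. By Lemma~\ref{lem:W}\eqref{W2}, it also passes to finite unions.

Let $w'$ be obtained from $w$ by exchanging $i=i_k$ and $j=i_{k+1}$. We show that $\phi^c_w$ and $\phi^c_{w'}$ agree on $\fX=\fB^c_w\cap\fB^c_{w'}$. Use the chain of $w$ with $J_k$ omitted. Fix a type occurring in $\fX$, and let $a$ be the value of $\chi_{J_{k-1}}$ on it. The factor $G=F_{J_{k+1}}/F_{J_{k-1}}$ has some class $\gamma'$, and
\[
\chi_{J_{k-1}\cup\{i\}}(F)=a+\chi_{\{i\}}(G),\qquad\chi_{J_{k-1}\cup\{j\}}(F)=a+\chi_{\{j\}}(G).
\]
So Lemma~\ref{lem:span} applies if we impose no condition on the other factors, and require $G$ to lie in $\fY_i\cap\fY_j$, where
\[
\fY_l=\{G\in\fM_{\gamma'}\mid\chi_{\{l\}}(G)\ge-c-a\}\qquad(l=i,j).
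\]
Hence $\sW(\fX)$ is topologically spanned by products
\[
\xi=u_r\cdots u_{k+2}\,z\,u_{k-1}\cdots u_0,\qquad z\in\sW(\fY_i\cap\fY_j).
\]
The image of $\xi$ in $\sW(\fB^c_w)$ depends only on the image of $z$ in $\sW(\fY_i)$. Apply Proposition~\ref{prop:PBW} to the chain $\emptyset\subset\{i\}\subset\{i,j\}$. It shows that this image is a limit of sums of products $u_{k+1}u_k$, where $u_{k+1}$ has cycle $m_jC_j$, and $u_k$ has cycle $m_iC_i$ and Euler characteristic $\ge-c-a$. Steps~2 and 3 now give
\[
\phi^c_w(\xi)=\sigma(u_r)\cdots\sigma(u_{k+2})\,\sigma(\bar z)\,\sigma(u_{k-1})\cdots\sigma(u_0),
\]
where $\bar z$ is the image of $z$ in $\bH_{\gamma'}$. Exchanging the roles of $i$ and $j$ gives the same formula for $\phi^c_{w'}(\xi)$.

\subsubsection*{Step 5: conclusion}

Let $c\ge\max(0,N-n)$, and let $w,w'$ be arbitrary. By Proposition~\ref{prop:sort}(2), $\fB^c_w\cap\fB^c_{w'}$ is a finite union of closed substacks, each of which lies in $\fB^{c+N}_v$ for all $v$ along a sequence of adjacent orderings from $w$ to $w'$. By Step~4 applied with $c+N$, the maps $\phi^c_w$ and $\phi^c_{w'}$ agree on each of them. Hence they agree on $\fB^c_w\cap\fB^c_{w'}$.

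By Proposition~\ref{prop:sort}(1) and Lemma~\ref{lem:W}\eqref{W2}, the maps $\phi^c_w$ therefore descend to a continuous map $\phi\colon\bH_\gamma\to B_\gamma$ with $\pi\phi=\mathsf{id}$. It does not depend on $c$. Taking $c$ large in \eqref{eq:phi}, we see that its image contains every element of class $\gamma$ of $B_{i_r}\cdots B_{i_1}$. So the image is dense by \eqref{eq:dense}. This proves Theorem~\ref{thm:glue}.\qed

\begin{remark}
If $C_i\cap C_j=\emptyset$, then $\bH_{ij,\gamma}=\prod_{\gamma'+\gamma''=\gamma}\bH_{i,\gamma'}\cotimes_{\sH_T^\bullet}\bH_{j,\gamma''}$. So $f_{ij}$ exists exactly when the images of $f_i$ and $f_j$ commute. Indeed, \ref{A2} applied to the product in one order or the other gives convergence as $\chi(\gamma')\to\pm\infty$.\label{rem:commute}
\end{remark}

\part{Loop Kac--Moody algebras and Yangians}\label{p:lie}

\section{The Lie algebra of a configuration}\label{s:lie}

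In this section, $T$ is trivial and $Q$ is connected. We identify $\fL_Q$ in the Dynkin and affine cases, and we prove Theorem~\ref{A}.

We grade $\fL_Q$ as follows. The elements $e_i(s^{-n}t^l)$ and $h_i(s^{-n}t^l)$ have classes $(C_i,n)$ and $(0,n)$, and vertical degree $2l$. The forms $s^{-n}t^ldt$ with $n\ge1$ and $l\ge0$ are a basis of $K_-$. The element $c(s^{-n}t^ldt)$ has class $(0,n)$ and vertical degree $2l+2$.

\subsection{Dynkin and affine graphs}

Let $Q$ be the Dynkin graph or the affine graph of a simple Lie algebra $\fg$. Put $A=R$ in the first case and $A=R[z^{\pm1}]$ in the second. By \cite{Kas}, the universal central extension of $\fg\otimes A$ is
\[
\ft=(\fg\otimes A)\oplus\Omega^1_A/dA,\qquad[x\otimes f,y\otimes g]=[x,y]\otimes fg+(x,y)\,g\,df.
\]
It is graded by $\Z^I\times\Z$. Here the simple roots are identified with the $C_i$, the variable $z$ has the degree of the minimal positive imaginary root, and $s^{-1}$ has degree $(0,1)$. Let $\ft^+$ be the sum of the pieces of degree $(\beta,n)$ with either $\beta>0$, or $\beta=0$ and $n>0$. For Dynkin $Q$, this is the Lie algebra $\fg^+_{\mathsf{ell}}$ of \cite{DPSSV}.

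\begin{proposition}\label{prop:uce}
If $Q$ is Dynkin or affine, then $\fL_Q\simeq\ft^+$.
\end{proposition}

\begin{proof}
We follow the method of \cite{MRY}. Let $\widetilde\fG$ be generated by $e_i(R)$, $\bar e_i(R)$, $h_i(R)$ and $c(K)$, subject to \eqref{L1}, \eqref{L2} and
\[
[h_i(f),\bar e_j(g)]=-a_{ij}\bar e_j(fg),\qquad[e_i(f),\bar e_j(g)]=\delta_{ij}\big(h_i(fg)+c(g\,df)\big).
\]
By the Leibniz rule, these formulas define a local Lie algebra. Hence $\widetilde\fG=\widetilde\fn^-\oplus\fh\oplus\widetilde\fn^+$, where $\fh=R^I\oplus K$, and $\widetilde\fn^+$ and $\widetilde\fn^-$ are free on $\bigoplus e_i(R)$ and $\bigoplus\bar e_i(R)$ respectively \cite{Kac}. The Chevalley generators of $\fg$, or of $\fg[z^{\pm1}]$, define a homomorphism $\widetilde\fG\to\ft$. It is onto, because it is onto modulo the center and $\ft$ is perfect.

For $|J|\le2$, let $\fr_J$ be its kernel on the free Lie algebra on $\bigoplus_{i\in J}e_i(R)$. Modulo \eqref{L3} and \eqref{L4}, that algebra is spanned by the $e_i(R)$ and, for an edge, by $[e_i(R),e_j(1)]$. So these relations generate $\fr_J$. Since $\fr_J$ contains no element of height one, it is stable under $\fh$ and all $\bar e_k(R)$. Therefore the ideal of $\widetilde\fn^+$ generated by the $\fr_J$ is an ideal of $\widetilde\fG$. Dividing by it and by its negative analogue gives a perfect Lie algebra $\fG=\fn^-\oplus\fh\oplus\fn^+$, in which $\fn^+$ is presented by \eqref{L3} and \eqref{L4}. Thus $\fL_Q$ is the subalgebra $\fn^+\oplus R_-^I\oplus K_-$ of $\fG$.

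It remains to show that the kernel $\fk$ of $\fG\to\ft$ vanishes. The elements $e_i(1)$ and $\bar e_i(1)$ act locally nilpotently, so the Weyl group of $Q$ permutes the weights $\beta$ of $\fk$. These lie in $\pm\N^I$, and none is a nonzero multiple of a simple root. So the positive ones form a stable set. An element of minimal height in an orbit pairs nonpositively with every simple root, hence it is isotropic. The same holds for the negative weights. All weights of $\fk$ are therefore in the radical of the Cartan matrix. It follows that the generators $e_i(R)$ and $\bar e_i(R)$ kill $\fk$. So $\fG$ is a perfect central extension of the centrally closed Lie algebra $\ft$, and $\fk=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}\label{ss:proofA}

Let $\mathcal J_M\subset\sU(\fL_Q)$ be the right ideal generated by the homogeneous elements with $\chi\le-M$. Define $\widehat\sU(\fL_Q)=\lim_M\sU(\fL_Q)/\mathcal J_M$, the limit being taken in each degree. Left multiplication by an element with $\chi=n$ sends $\mathcal J_{M+n}$ into $\mathcal J_M$. So $\widehat\sU(\fL_Q)$ is admissible. By \ref{A2}, a morphism from it to an admissible algebra $B$ is the same thing as a graded Lie homomorphism $\fL_Q\to B$. For Dynkin $Q$, the PBW theorem shows that this is the completion by slopes used in \cite{DPSSV}.

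We use the following result for the singularities $A_1$ and $A_2$.

\begin{theorem}[{\cite[Theorems A(i) and B(ii), \S III.7]{DPSSV}}]\label{thm:source}
For the exceptional curve $Z$ of a Kleinian resolution $X$, there is an isomorphism of graded topological algebras $\HA_{X,Z}\simeq\widehat\sU(\ft^+)$. It identifies $\HA_{X,C_i}\to\HA_{X,Z}$ with the map induced by the $i$-th root embedding $\mathfrak{sl}_2\to\fg$. It intertwines the actions of tautological classes.
\end{theorem}

A chain of one or two $(-2)$-curves on any smooth surface contracts to a rational double point of type $A_1$ or $A_2$ \cite{Art}. So its formal neighborhood is the standard one, and the COHA depends only on that neighborhood \cite{DPSSV1}. The resulting isomorphism $\bH_i\simeq\widehat\sU(\fL_{A_1})$ does not depend on the identification of formal neighborhoods. Indeed, conjugating by the scaling of the fibers joins any automorphism of the formal neighborhood of $\PP^1\subset T^\ast\PP^1$ to a linear one, and the linear automorphisms form a connected group.

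\begin{theorem}\label{thm:main}
For every connected configuration, $\HA^\alg_{X,Z}\simeq\widehat\sU(\fL_Q)$.
\end{theorem}

\begin{proof}
Let $B$ be admissible. By Theorems~\ref{thm:glue} and \ref{thm:source}, Proposition~\ref{prop:uce} and Remark~\ref{rem:commute}, a morphism $\bH\to B$ is a family of graded Lie homomorphisms $\fL_{A_1}\to B$, indexed by $I$, with two properties. Those at adjacent vertices extend to $\fL_{A_2}$, and those at distinct non-adjacent vertices commute. The copies of $K_-$ are identified along each edge, so they all coincide because $Q$ is connected. The remaining conditions are exactly \eqref{L1}--\eqref{L4}. Thus $\bH$ and $\widehat\sU(\fL_Q)$ corepresent the same functor. Finally, $\bH=\HA^\alg_{X,Z}$ by Corollary~\ref{cor:gen}.
\end{proof}

\begin{remark}
A torus action on a rational double point of type $A$ lifts, after an isogeny, to $\C[[x,y]]$, where it can be linearized. So in Theorem~\ref{thm:glue}, the algebras attached to vertices and edges are base changes of the algebras $\Y^+_\infty$ of \cite[Theorem~A(ii)]{DPSSV}.
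\end{remark}

\section{Purity}\label{s:pure}

In this section, we prove Theorem~\ref{C} in the following form.

\begin{theorem}\label{thm:pure}
In cases \ref{Ca} and \ref{Cb}, all the stacks $\fM_\gamma$ are pure.
\end{theorem}

Together with Lemma~\ref{lem:HN}\eqref{HN3}, Lemma~\ref{lem:W}\eqref{W4} and Corollary~\ref{cor:gen}, this gives Theorem~\ref{C}. It also shows that $\HA^T_{X,Z}$ is topologically free over $\sH^\bullet_T$ and specializes to $\HA_{X,Z}$, which proves the Corollary. In both cases $Z$ is simply connected, so $\fN(Z)$ is pure. By Lemma~\ref{lem:HN}\eqref{HN1}, it remains to treat the semistable stacks.

\subsection{Kodaira fibers}

Choose a generic polarization, and let $\mathsf f$ be the class of a fiber. By Lemma~\ref{lem:HN}\eqref{HN2} and Zariski's lemma, we need only consider classes $mv$, where $v=(a\mathsf f,b)$ with $a,b>0$ coprime.

Since there is a section, $v$ is primitive. So semistable sheaves on $X$ of numerical class $v$ are stable, and their moduli space $M$ is projective. It is fine, because twisting by the section changes $\chi$ from $b$ to $a+b$. A stable sheaf $E$ with class in $\Q v$ is supported on one fiber. Hence $E\otimes\omega_X\simeq E$ and $\dim\Ext^1(E,E)=2$.

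By \cite{At}, the determinant identifies the stable bundles of rank $a$ and degree $b$ on a smooth fiber with the line bundles of degree $b$. These bundles therefore form a two-dimensional family in $M$. Since all tangent spaces of $M$ have dimension two, the closure $Y$ of this family is a smooth connected component. It is birational to $X$ over the base curve.

We now use \cite[Corollary~2.8]{BM}: a smooth, complete, fine, two-dimensional moduli space of stable sheaves with $E\otimes\omega_X\simeq E$ is derived equivalent to $X$ through its universal sheaf. In particular, $Y$ and $X$ have the same Euler number. As $X$ is relatively minimal, $Y\simeq X$ over the base.

Suppose that a stable sheaf with class in $\Q v$ does not occur in $Y$. Then $\Hom$, $\Ext^2$ and $\chi$ between it and every member of $Y$ vanish, hence so does $\Ext^1$. The equivalence rules this out. So the semistable sheaves of class $mv$ are exactly the transforms of the sheaves of length $m$ on $Y$. The equivalence is linear over the base, so it identifies $\fM^\sst_{mv}$ with the component of length $m$ of $\fN(Z)$. This stack is pure.\qed

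\subsection{Star-shaped configurations}

We follow Davison's argument for Higgs bundles \cite{Dav}. The surface $X$ has trivial canonical bundle, and $H_2(X,\Z)=\bigoplus\Z[C_i]$. As $\lambda\in\Gm$ tends to $0$, it moves any compact subset of $X$ into any given neighborhood of $Z$. Fix a smooth projective equivariant compactification $\overline X$ with a polarization.

Effective divisors of fixed degree on $\overline X$ form a projective scheme with a linear $\Gm$-action. Those contained in $X$ with homology class $\beta$ form an invariant open subscheme $\mathcal B$. For $D\in\mathcal B$, the limit of $\lambda D$ is supported on $Z$ and has class $\beta$. So it is the point $o=\sum m_iC_i$ of $\mathcal B$. An invariant affine neighborhood of $o$ thus contains all of $\mathcal B$. In other words, $\mathcal B$ is affine and is contracted to $o$.

Let $p\colon\mathcal M\to M$ be the map from the stack of semistable sheaves with $\chi=n$ and Fitting support in $\mathcal B$ to its moduli space. The support map $h\colon M\to\mathcal B$ is projective. By \cite[Theorem~C]{Dav}, for compactly supported semistable sheaves on a smooth quasi-projective surface with trivial canonical bundle, the complex of mixed Hodge modules $p_!\Q$ is pure. Hence $\mathcal F=h_\ast p_!\Q$ is pure, and it is $\Gm$-equivariant.

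By the contraction principle, $H^d(\mathcal B,\mathcal F)\simeq H^d(\mathcal F_o)$. The left-hand side has weights $\ge d$, and the right-hand side has weights $\le d$. By base change, $H^d(\mathcal F_o)=H^d_c(\fM^\sst_{(\beta,n)})$. This is dual to Borel--Moore homology, so $\fM^\sst_{(\beta,n)}$ is pure.\qed

\section{Yangians of simply laced quivers}\label{s:quiver}

In this section, we apply the gluing argument to a quiver $Q$ whose underlying graph has no loops and no multiple edges. Let $\Lambda_{\mathbf d}$ be the stack of nilpotent modules of dimension $\mathbf d\in\N^I$ over the preprojective algebra. Let $T$ be the maximal torus of \cite[\S II.2]{DPSSV}, and put $\HA_{\mathbf d}=\sH(\Lambda_{\mathbf d})$. Let $\Lambda^i_{\mathbf d}$ be the closed substack of modules that contain the simple module at $i$. We use three facts from \cite[\S\S II.2--II.4, II.6]{DPSSV}.
\begin{itemize}
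\item The stacks $\Lambda_{\mathbf d}$ and $\Lambda_{\mathbf d}\smallsetminus\Lambda^i_{\mathbf d}$ are pure.
\item The graded dimension of $\bigoplus\HA_{\mathbf d}$ is given by Kac polynomials. For a Dynkin quiver it is that of $\sU(\fn[t])\otimes\sH^\bullet_T$, where $\fn$ is the nilpotent half of the semisimple Lie algebra.
\item The negative half $\Y^-_Q$ of the Yangian is generated by elements $x^-_{i,\ell}$ that satisfy the quadratic and Serre relations. There is a graded surjective algebra homomorphism $\Phi\colon\Y^-_Q\to\bigoplus\HA_{\mathbf d}$, which sends $x^-_{i,\ell}$ into $\HA_{\alpha_i}$.
\end{itemize}

\begin{theorem}\label{thm:quiver}
The homomorphism $\Phi$ is bijective.
\end{theorem}

\begin{proof}
Suppose first that $\mathbf d$ is supported on a set $J$ of at most two vertices. Filter the subalgebra generated by the $x^-_{i,\ell}$ with $i\in J$ by placing $x^-_{i,\ell}$ in degree $\ell$. The leading terms of the relations present $\fn_J[t]$, as in the proof of Proposition~\ref{prop:uce}. So this subalgebra is no larger than $\sU(\fn_J[t])\otimes\sH^\bullet_T$, and $\Phi$ is bijective in degree $\mathbf d$.

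Now let $\mathbf d$ have larger support. By induction, $\Phi$ has an inverse $\sigma$ in all degrees smaller than $\mathbf d$. For $J\subset I$, stratify by the dimension of the largest submodule supported on $J$. By the 2-Calabi--Yau property, the strata are vector bundle stacks, and the analogues of \ref{T} and Lemma~\ref{lem:span} hold.

Take $J=\{i\}$, and let $P_{\mathbf e}\subset\HA_{\mathbf e}$ lift the non-equivariant homology of $\Lambda_{\mathbf e}\smallsetminus\Lambda^i_{\mathbf e}$. As in Proposition~\ref{prop:PBW}, for all $\mathbf e$ we have
\[
\HA_{\mathbf e}\simeq\bigoplus_{l\ge0}P_{\mathbf e-l\alpha_i}\otimes\HA_{l\alpha_i},\qquad\sH(\Lambda^i_{\mathbf e})\simeq\bigoplus_{l\ge1}P_{\mathbf e-l\alpha_i}\otimes\HA_{l\alpha_i}.
\]
Define $\phi_i\colon\sH(\Lambda^i_{\mathbf d})\to\Y^-_Q$ by $\phi_i(xy)=\sigma(x)\sigma(y)$, using the second decomposition. By the first one, this formula holds for all $x\in\HA_{\mathbf d-l\alpha_i}$ and $y\in\HA_{l\alpha_i}$ with $l\ge1$.

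Next take $J=\{i,j\}$. Then $\sW(\Lambda^i_{\mathbf d}\cap\Lambda^j_{\mathbf d})$ is spanned by products $xz$, where $z\in\sW(\Lambda^i_{\mathbf e}\cap\Lambda^j_{\mathbf e})$ and $\mathbf e$ is supported on $J$. Expanding $z$ in $\sH(\Lambda^i_{\mathbf e})$ gives $\phi_i(xz)=\sigma(x)\sigma(\bar z)$, where $\bar z$ is the image of $z$ in $\HA_{\mathbf e}$. The same holds for $\phi_j$.

A nonzero nilpotent module has a simple submodule, so the $\Lambda^i_{\mathbf d}$ cover $\Lambda_{\mathbf d}$. By Lemma~\ref{lem:W}\eqref{W2} and purity, the $\phi_i$ descend to a section of $\Phi$ on $\HA_{\mathbf d}$. Its image contains every monomial of degree $\mathbf d$ in the generators. So it is onto, and $\Phi$ is bijective in degree $\mathbf d$.
\end{proof}

\section{Appendix: Zero-dimensional sheaves on a configuration with cycles}\label{s:app}

We complete Step~1 of the proof of Theorem~\ref{thm:glue}, and we keep its notation. From Part~\ref{p:lie} we use only the identifications in types $A_1$ and $A_2$.

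\begin{proposition}\label{prop:cycles}
If $T$ is trivial and $Z$ is connected, then $\pi\colon B^0\to\bH^0$ is bijective.
\end{proposition}

\begin{proof}
The map is onto by Corollary~\ref{cor:gen}. Let $\fh_-=R_-^I\oplus K_-$, with the bracket \eqref{L1}. By Theorem~\ref{thm:source} and \eqref{eq:dense}, $B^0$ is a quotient of $\sU(\fh_-)$. So it suffices to show that $\rho\colon\sU(\fh_-)\to\bH^0$ is injective.

Choose $q_i\in C_i$ lying on no other component. Let $D_i$ be the formal curve through $q_i$ that corresponds to a fiber of $T^\ast\PP^1$. The assignment $F\mapsto R\Gamma(F\otimes^L\mathcal O_{D_i})$ defines a perfect complex on $\fN(Z)$, additive in exact sequences. For $k\ge1$, its Chern character $\mathsf{ch}_k$ therefore acts on $\bH^0$ by a derivation $\partial_{i,k}$. It kills the image of $\bH^0_j$ for $j\ne i$. On $\bH^0_i$ it is the tautological class $(p_k(z_0)-p_k(z_1))/k!$ of \cite[\S\S II.6.1, III.7]{DPSSV}, which acts as a nonzero multiple of $\mathsf{ad}(h\otimes t^k)$, with $h$ the coroot of $\mathfrak{sl}_2$. After rescaling, $\partial_{i,k}$ thus lifts to the derivation of $\sU(\fh_-)$ given by
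\[
h_j(s^{-n}t^l)\longmapsto\delta_{ij}\,c(s^{-n}t^{l+k-1}dt),\qquad c(\kappa)\longmapsto0.
\]
Filter $\sU(\fh_-)$ by the degree in the $h_j$. Let $u\notin\Sym(K_-)$, and choose $i$ such that some $h_i(s^{-n}t^l)$ occurs in its symbol. For large $k$, the central variables produced by $\partial_{i,k}$ do not occur in $u$. Then $\partial_{i,k}u$ is nonzero and has smaller degree. We draw two conclusions. First, an element killed by all $\partial_{i,k}$ lies in $\Sym(K_-)$. Second, since $\ker\rho$ is stable under the $\partial_{i,k}$, the map $\rho$ is injective as soon as it is injective on $\Sym(K_-)$.

We now use the theorem of Kapranov and Vasserot \cite{KV}. For a smooth quasi-projective surface $Y$, the homology of its stack of zero-dimensional sheaves is isomorphic to the graded symmetric algebra $\Sym(\sH(Y)\otimes K_-)$ as a bigraded vector space. Here $s^{-n}t^ldt$ has length $n$ and homological degree $-2l-2$. Let $Y$ be projective, and let $p\in Y$. Then $\sH(Y)\simeq\sH(Y\smallsetminus p)\oplus\Q$. Writing $P$ for the bigraded dimension of homology, we get
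\begin{equation}\label{eq:KV}
P(\fN(Y))=P(\fN(Y\smallsetminus p))\cdot\dim\Sym(K_-).
\end{equation}
Stratify $\fN(Y)$ by the length at $p$. For $Y=\PP^2$, all strata have even homology, so \eqref{eq:KV} gives $P(\fN(p))=\dim\Sym(K_-)$. For a smooth compactification $Y$ of $X$, \eqref{eq:KV} then forces all connecting maps to vanish. So $\sH(\fN(p))\to\sH(\fN(Y))$ is injective.

Take $p\in C_i\smallsetminus\{q_i\}$. This injective map factors through $\bH^0_i\to\bH^0$. The image of $\sH(\fN(p))$ in $\bH^0_i$ is killed by all $\partial_{i,k}$. By the first conclusion, applied to the single curve $C_i$, it lies in $\Sym(K_-)$. It equals $\Sym(K_-)$ by the dimension count. Hence $\rho$ is injective on $\Sym(K_-)$, as required.
\end{proof}

\end{document}
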